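# The $n$-or-$\infty$ conjecture fails near Zoll contact forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$ and every $m\ge n$ we construct a smooth strictly convex hypersurface in $\mathbb R^{2n}$, arbitrarily $C^\infty$-close to the round sphere, with exactly $m$ closed characteristics. This disproves the $n$-or-$\infty$ conjecture. We also construct smooth Hamiltonian diffeomorphisms of $\mathbb{CP}^n$, $n\ge3$, with any finite number $m\ge n+1$ of periodic points, all of them fixed. Hence the Hofer–Zehnder conjecture is false when fixed points are counted geometrically. The construction inserts a single rest point into a quasi-periodic Hamiltonian flow without creating any other periodic orbit.

## 1. Introduction

Stalljohann [St] proved that a $C^0$-small, $C^1$-bounded conformal perturbation of a Zoll contact form has a closed Reeb orbit through the perturbed region. He also showed that it has either two closed orbits or a very short one. Behind such results lies the question of which numbers of closed orbits can occur. For the standard contact sphere the expected answer has been the following; see [CGG1, CGG2, LO].

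**The $n$-or-$\infty$ conjecture.** *A smooth star-shaped (in particular, convex) hypersurface in $\mathbb R^{2n}$ has either exactly $n$ or infinitely many prime closed characteristics.*

Its counterpart for maps is the Hofer–Zehnder conjecture [HZ, p. 263]: a Hamiltonian diffeomorphism of $\mathbb{CP}^n$ with more than $n+1$ fixed points has infinitely many periodic points. A related conjecture of Wang, Hu and Long ([WHL]; see [LO, Conjecture 2]) says that if a convex hypersurface has finitely many closed characteristics, then all of them are irrationally elliptic.

### Previously known results

- For $n=2$ the $n$-or-$\infty$ conjecture holds. This is due to Hofer, Wysocki and Zehnder [HWZ] in the convex case, and to Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu [CHHL] in general.
- Çineli, Ginzburg and Gürel [CGG1] proved that dynamically convex hypersurfaces have at least $n$ closed characteristics. They proved the conjecture for those that are also non-degenerate and centrally symmetric.
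- Without symmetry, they proved the upper bound $2n-3$ for non-degenerate dynamically convex flows with finitely many closed orbits, $n\ge3$ [CGG2]. They note there that every known Reeb flow on the standard sphere with finitely many closed orbits has the orbit data of an irrational ellipsoid.
- The Hofer–Zehnder conjecture holds on $\mathbb{CP}^1$ by Franks [Fr]. Shelukhin [Sh] proved it on $\mathbb{CP}^n$ when fixed points are counted by the rank of their local Floer homology.

Analogous dichotomies were known to fail in other settings, namely for non-Hamiltonian symplectic maps [ABF] and for Hamiltonian flows built with plugs, which need not be Reeb flows (see [AGZ]).

### New results

Throughout, smooth means $C^\infty$.

**Theorem 1.** *Let $(\Sigma,\alpha_0)$ be a closed connected Zoll contact manifold with orbit space $M$. Suppose that a torus of dimension at least $3$ acts on $\Sigma$ preserving $\alpha_0$, and that the induced action on $M$ has finite kernel and exactly $m_0<\infty$ fixed points. Then for every $m\ge m_0$ there are arbitrarily $C^\infty$-small functions $f$ such that $e^f\alpha_0$ has exactly $m$ prime closed Reeb orbits. For $m-m_0$ of these orbits, the linearized return map is the identity. In particular:*

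*(a) For $n\ge4$ and $m\ge n$, there are smooth, strictly convex, centrally symmetric hypersurfaces in $\mathbb R^{2n}$, arbitrarily $C^\infty$-close to the round sphere, with exactly $m$ closed characteristics.*

*(b) For $n\ge5$ and $m\ge2\lfloor (n+1)/2\rfloor$, there are irreversible Finsler metrics on $S^n$, arbitrarily $C^\infty$-close to the round metric, with exactly $m$ prime closed geodesics.*

Part (a) disproves the $n$-or-$\infty$ conjecture and the Wang–Hu–Long conjecture for every $n\ge4$. It also shows that non-degeneracy cannot be removed from the upper bounds in [CGG1, CGG2].

**Theorem 2.** *For $n\ge3$ and $m\ge n+1$, there is a smooth autonomous Hamiltonian diffeomorphism of $\mathbb{CP}^n$ with exactly $m$ fixed points and no other periodic points.*

**Theorem 3.** *For $n\ge4$ and almost every rotation vector, there is a smooth Hamiltonian diffeomorphism of $\mathbb{CP}^n$ that has exactly $n+1$ periodic points, agrees near them with the rotation by that vector, and has a non-recurrent point. In particular, it is not topologically conjugate to a rotation, and no sequence of its positive iterates converges to the identity.*

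Theorem 3 gives negative answers to the higher-dimensional versions of Herman's question on Diophantine pseudo-rotations and of Bramham's question on $C^0$-rigidity; see [Br, Questions 2 and 3] and [GG].

We do not settle the cases of $\mathbb R^6$ and $\mathbb{CP}^2$, or the non-degenerate version of the $n$-or-$\infty$ conjecture.

### The local theorem

Let $\mathbb T=\mathbb R/\mathbb Z$ and $d\ge3$. Write $q=(y,x)\in\mathbb T^2\times\mathbb T^{d-2}$, and likewise $\nu=(\nu_y,\nu_x)\in\mathbb Z^d$. Call $\theta\in\mathbb R^d$ *admissible* if $\nu\cdot\theta\neq0$ for all $\nu\ne0$ and
$$\sum_{\nu\ne0}|\nu\cdot\theta|^{-1}(1+|\nu_y|)^{-1-\eta}(1+|\nu_x|)^{-d}<\infty\qquad\text{for all }\eta>0.\tag{1}$$
Almost every $\theta$ is admissible (Lemma 5). From now on, rest points count as periodic orbits.

**Theorem 4.** *Let $\theta$ be admissible, $l\ge0$ and $\delta>0$. There is a smooth function $\mathcal H(q,p,\lambda)$ on $\mathbb T^d\times\mathbb R^d\times\mathbb R^l$ with the following properties.*

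1. *$\mathcal H=\theta\cdot p$ for $|(p,\lambda)|\ge\delta$.*
2. *The 2-jet of $\mathcal H$ vanishes at $o=(0,0,0)$.*
3. *The point $o$ is the only periodic orbit of $\dot q=\partial_p\mathcal H$, $\dot p=-\partial_q\mathcal H$, $\dot\lambda=0$.*
4. *The torus $\{p=0,\lambda=0\}$ is invariant. On it, $\dot q=\phi(q)\theta$, where $\phi\ge0$ vanishes only at $q=0$.*

**Idea of the proof.** Flows as in item 4 are classical Stepanoff flows [Ox]. The cotangent lift $\phi(q)P$, where $P=\theta\cdot p$, has no non-constant periodic orbits. However, it has a whole plane of rest points and is not a compactly supported perturbation of $P$. We must let the Hamiltonian depend on the other momenta without changing the frequency of any invariant torus.

Frequencies can be held fixed by counterterms, as in Moser [Mo]. The difficulty is smoothness: near the rest point, the counterterms must distinguish tori whose energies are extremely close.

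We therefore use a model of the form $P|y|^2+\psi(x,P)$ with $\psi$ flat at the origin. Near $y=0$, it separates tori whose energies differ by about $\epsilon$ to a distance $\epsilon^{o(1)}$. Because $y$ is two-dimensional, orbits spend a fraction $\epsilon^{o(1)}$ of their time there. So a smooth counterterm placed there suffices (Lemma 10). The variable $x$ cancels a logarithmic divergence, which is why we need $d\ge3$.

## 2. Theorems 1–3 follow from Theorem 4

Let a $d$-torus, $d\geq3$, act on a closed connected symplectic manifold $(M,\omega)$ with finite kernel and moment map $\mu$. Divide by the kernel, so that the action is free on an open dense set. By the local normal form [GS], a free orbit has arbitrarily small invariant neighbourhoods
$$\mathbb T^d\times\{|p|<r\}\times\{|\xi|<r\}\subset T^*\mathbb T^d\times\mathbb C^{\dim M/2-d}$$
on which $\mu=p+\text{const}$. We call them *tubes*.

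Fix an admissible $\theta$ and finitely many tubes with disjoint closures. In each tube, replace the term $\theta\cdot p$ of $\theta\cdot\mu$ by $\mathcal H(q,p,|\xi|^2)$, with $\delta<\min(r,r^2)$. This gives a smooth function $H_M$ on $M$.

The flow of $H_M$ preserves each tube, and inside a tube it preserves $|\xi|^2$. By Theorem 4, each tube contains exactly one periodic orbit. That orbit is a critical point with zero Hessian.

**Proof of Theorem 2.** Use the standard $\mathbb T^n$-action and $m-n-1$ tubes. Choose $\theta$ with $1,\theta_1,\dots,\theta_n$ rationally independent. Outside the tubes, the time-one map of $H_M$ is a topological generator of $\mathbb T^n$, so its periodic points there are the $n+1$ fixed points of the action. A periodic point in a tube lies on a periodic orbit of the flow, so it is the critical point. ∎

**Proof of Theorem 1.** We lift to $\Sigma$ in the manner of Katok [Ka] and [AGZ]. Normalize the period of the Reeb field $R_0$ of $\alpha_0$ to be $1$. The form $d\alpha_0$ descends to a symplectic form $\omega$ on $M$. The action on $M$ is Hamiltonian, with $\theta\cdot\mu=\alpha_0(X_\theta)$, where $X_\theta$ is the generating vector field on $\Sigma$.

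For a positive function $A$ on $M$, let $\widetilde X_A$ be the horizontal lift of the field defined by $\iota_{X_A}\omega=-dA$. The field $AR_0+\widetilde X_A$ preserves $\alpha_0$ and $A$, and $\alpha_0/A$ takes the value $1$ on it. Hence it is the Reeb field of $\alpha_0/A$.

Use $m-m_0$ tubes and take $A=1+tH_M$. Here $t>0$ is small and $1,t\theta_1,\dots,t\theta_d$ are rationally independent, which excludes only countably many $t$.

Over the complement of the tubes, the Reeb field is $R_0+tX_\theta$. Its orbits are dense in the orbits of $S^1\times\mathbb T^d$. So its closed orbits there are exactly the $m_0$ fibres over the fixed points.

A closed orbit over a tube projects to a periodic orbit of $H_M$. It is therefore the fibre over the critical point. Its linearized return map is the identity because the Hessian vanishes.

For (a), use the standard $\mathbb T^{n-1}$-action on $\mathbb{CP}^{n-1}$. The hypersurface is $\{v\in\mathbb C^n:\pi|v|^2A([v])=1\}$.

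For (b), use the round unit cotangent bundle and a maximal torus of $SO(n+1)$, which has dimension $d=\lfloor(n+1)/2\rfloor$. Here $M$ is the Grassmannian of oriented 2-planes, and there are $2d$ fixed points. For small $t$, the hypersurface in $T^*S^n$ corresponding to $\alpha_0/A$ is fibrewise strictly convex, so it defines a Finsler metric. ∎

**Proof of Theorem 3.** Take $1,\theta_1,\dots,\theta_n$ rationally independent, with $(\theta_1,\theta_2,\theta_3)$ admissible. In one tube for the $\mathbb T^n$-action, replace $\sum_{i\le3}\theta_ip_i$ by the function $\mathcal H$ for $d=3$, with $\lambda=(p_4,\dots,p_n)$.

A periodic point of the time-one map in the tube must lie over $o$. Over $o$, the remaining angles rotate by $(\theta_4,\dots,\theta_n)$, so there is no such point. By item 4, some points not over $o$ converge to the torus over $o$. These points are not recurrent. ∎

## 3. Preliminaries

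**Lemma 5.** *Almost every $\theta$ is admissible.*

*Proof.* Restrict $\theta$ to a ball. The set $\{|\nu\cdot\theta|<|\nu|^{-d}\}$ has measure $O(|\nu|^{-d-1})$, so almost every $\theta$ lies in only finitely many of these sets. Moreover, for $0<\eta\le1$,
$$\int\min(|\nu\cdot\theta|^{-1},|\nu|^d)\,d\theta\le C\frac{\log(2+|\nu|)}{|\nu|}\le C_\eta(1+|\nu_y|)^{-1+\eta/2}.$$
Since $\sum(1+|\nu_y|)^{-2-\eta/2}(1+|\nu_x|)^{-d}<\infty$, the series (1) converges almost everywhere. Apply this to a sequence $\eta\to0$. ∎

Fix an admissible $\theta$. We use the coordinates
$$P=\theta\cdot p,\qquad z=(p_2,\dots,p_d,\lambda).$$
Wherever $\partial_zH=0$, Hamilton's equations for $H(q,P,z)$ give $\dot q=(\partial_PH)\,\theta$.

Put $\partial_\theta=\theta\cdot\partial_q$ and $\nabla'=(\partial_{q_2},\dots,\partial_{q_d},0)$. For a function $S(q,E,a)$, with $E\in\mathbb R$ and $a$ in $z$-space, define a map into $(q,P,z)$-space by
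$$\Psi_S(q,E,a)=(q,\;E+\partial_\theta S,\;a+\nabla'S).$$

**Lemma 6 (Jacobi).** *Suppose $H\circ\Psi_S=E$ for $(E,a)$ in an open set. Then each torus $\Psi_S(\mathbb T^d\times\{(E,a)\})$ is invariant and contains no periodic orbit.*

*Proof.* Write $E=\theta\cdot I$ and $a=(I_2,\dots,I_d,\lambda)$. In the original coordinates the hypothesis reads $H(q,I+\partial_qS,\lambda)=\theta\cdot I$. Differentiating in $q$ gives invariance. Differentiating in $I$ gives $\frac d{dt}(q+\partial_IS)=\theta$ along orbits in the torus. A period $T>0$ would give $T\theta\in\mathbb Z^d$, which is impossible. ∎

## 4. The model Hamiltonians

Fix a smooth function $u:\mathbb T^2\to[0,2]$ that equals $2\pi|y|^2$ on the disc $\Delta=\{2\pi|y|^2\le1\}$ and is at least $1$ off $\Delta$. Then $|\nabla u|\le C\sqrt u$, and $u$ pushes area on $\Delta$ forward to $\frac12dt$ on $[0,1]$.

Fix a smooth function $b:\mathbb R^{d-2}\to[-1,1]$, supported in $\{|x|<4\}$, with $b=1$ on $\{|x|\le1\}$ and $\int b=0$. For $i\ge1$, regard $b_i(x)=b(4^{i+2}x)$ as a function on $\mathbb T^{d-2}$. For $i<j$ we have $b_i=1$ on $\operatorname{supp}b_j$.

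For each integer $N\ge1$, fix a smooth function $T_N$ that equals $0$ on $(-\infty,0]$, equals $1$ on $[1+\frac1N,\infty)$, and satisfies $0\le T_N'\le1-\frac1{4N}$.

Let $N_1\le N_2\le\cdots$ be positive integers, to be chosen in Section 7. Set
$$\epsilon_1=h_1=1,\qquad \epsilon_{i+1}=e^{-i}\epsilon_i,\qquad h_{i+1}=e^{-i/N_i}h_i,\qquad E_i=\epsilon_ih_i,$$
$$\tau_i(E)=i\,T_{N_i}\!\left(i^{-1}\log(E_i/|E|)\right),\qquad\tau_i(0)=i.$$
Thus $\tau_i=0$ for $|E|\ge E_i$, and $\tau_i=i$ for $|E|\le E_{i+1}$.

For $j\ge1$ and $s\in[0,1]$, define
$$L(x,E)=\sum_{i<j}b_i(x)\tau_i(E)+s\,b_j(x)\tau_j(E),\qquad G(x,E)=Ee^{L(x,E)}.$$
We usually suppress the indices $j,s$. At most one $\tau_i'$ is non-zero at a given $E$. Hence
$$\tfrac1{4N_j}\le1+E\,\partial_EL\le2,\qquad\int L\,dx=0.\tag{2}$$
So $G(x,\cdot)$ is an odd increasing diffeomorphism of $\mathbb R$. Write its inverse as
$$\psi(x,P)=P\,\Phi(x,P),\qquad\Phi=e^{-L(x,\psi)}.$$

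If the last non-zero term of $L(x,E)$ has index $i$, then
$$L(x,E)\ge\log(1/\epsilon_i)-i\ge-1.\tag{3}$$
Consequently
$$\epsilon_{j+1}\le\Phi\le3,\qquad\tfrac12\Phi\le\partial_P\psi\le4N_j\Phi.\tag{4}$$
Also $|G(x,E)|\le G_{j,1}(0,|E|)$, and $G_{j,s}(0,E_i)=h_i$ for $i\le j$. Therefore
$$|E|\le E_i\ \Longrightarrow\ |G(x,E)|\le h_i\qquad(i\le j).\tag{5}$$

Now put
$$K(q,P)=P\,u(y)+\psi(x,P),$$
and let $k(q,E)$ be its inverse in $P$. Define
$$F(E)=\int k(q,E)\,dq,\qquad H_{j,s}=F\circ K,\qquad g(q,E)=k(q,F^{-1}(E)).$$
The level set $\{H_{j,s}=E\}$ is the graph $\{P=g(q,E)\}$, and
$$\int g\,dq=E,\qquad\int\partial_Eg\,dq=1.\tag{6}$$
Write $H_j=H_{j,0}$, so that $H_{j,1}=H_{j+1}$.

Let $k_t(x,E)$ be the solution $P$ of $Pt+\psi(x,P)=E$. Then $k=k_{u(y)}$, $k_0=G$ and $\partial_tk_t=-k_t\,\partial_Ek_t$. Integrating over $t\in[0,1]$ gives, for any smooth $v(x,P)$,
$$\int_{y\in\Delta}(P\partial_Pv)(x,k)\,\partial_Ek\,dq=\frac12\int\big(v(x,G)-v(x,k_1)\big)\,dx.\tag{7}$$
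For $E\neq0$ we may take $v=\log|P|$. Since $\int L\,dx=0$ and $E/k_1=1+\Phi(x,k_1)$, we obtain
$$F'(E)=\frac12\int\log\big(1+\Phi(x,k_1)\big)\,dx+\int_{y\notin\Delta}\frac{dq}{u+\partial_P\psi(x,k)}.\tag{8}$$
By continuity this also holds at $E=0$. The point of (8) is that it involves only the region $u\ge1$.

From (4), (8) and $F(E)/E=\int(u+\Phi(x,k))^{-1}dq$, we get
$$\tfrac15\le F(E)/E\le2,\qquad\tfrac1{14N_j}\le F'\le2.\tag{9}$$

The main step is to interpolate between $H_j$ and $H_{j+1}$ in the variable $z$. Put $\rho_j=10^{-j}$.

**Proposition 7.** *For every $N$ there is $J(N)$ with the following property. If $j\ge J(N)$ and $N_1\le\dots\le N_j=N$, then there are a smooth function $\widetilde H_j(q,P,z)$ and a compact set $Z_j\subset\{|P|\le1,\ 2\rho_j\le|z|\le5\rho_j\}$ such that:*

*(i) $\widetilde H_j=H_{j+1}$ for $|z|\le2\rho_j$, and $\widetilde H_j=H_j$ if $|z|\ge5\rho_j$ or $|P|\ge1$.*

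*(ii) Outside $Z_j$, we have $\partial_z\widetilde H_j=0$ and $\partial_P\widetilde H_j>0$.*

*(iii) Every orbit of $\widetilde H_j$ that meets $Z_j$ is non-periodic and stays in $\{|P|\le1,\ \rho_j<|z|<6\rho_j\}$.*

*(iv) $\|\widetilde H_j-H_j\|_{C^r}\le\epsilon_j^{1/2}h_j^{-r}$ for $0\le r\le N$.*

## 5. Estimates

### Conventions

In Sections 5 and 6, $N$ is fixed, $N_j=N$, and $j$ is large. Write
$$\epsilon=\epsilon_j=e^{-j(j-1)/2},\qquad h=h_j,\qquad\rho=\rho_j,\qquad\kappa=h^{1/(2N)}.$$
Then $\epsilon\le h\le\epsilon^{1/N}$ and $\kappa\le\epsilon^{1/(2N^2)}$.

We write $A\lesssim A'$ if, for every $\eta>0$, we have $A\le\epsilon^{-\eta}A'$ for all sufficiently large $j$. The threshold may depend on $\eta$, on $N$, on the order of the derivative being estimated, and on the iteration step in Section 6. It does not depend on the point or on $N_1,\dots,N_{j-1}$.

In particular, $C^j\lesssim1$ for every constant $C$. Any quantity that is $\lesssim\kappa$ is $o(\rho)$.

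Fix a cutoff $\chi$ with values in $[0,1]$, equal to $1$ on $\{|z|\le3\}$ and to $0$ on $\{|z|\ge4\}$. Substitute
$$s=\chi(z/\rho)$$
in all the objects of Section 4, and write $H(q,P,z)=H_{j,s}(q,P)$. All derivatives of $s$ are $\lesssim1$.

We consider values $|E|\le8h$ of $H$. By (9), they correspond to values of $K$ of modulus at most $40h$. Put
$$[P]=|P|+h,\qquad\langle E\rangle=|E|+\epsilon h,\qquad\sigma=\langle E\rangle/\kappa,\qquad\Omega=\frac1{u+\sigma}.$$
For large $j$ we have $\epsilon^2\le\sigma\le1$. Since $y$ is two-dimensional,
$$\int\Omega\,dq\le C\log(2/\sigma)\lesssim1.\tag{10}$$

For a positive weight $W$, we define three classes of functions by bounds on derivatives of all orders:
$$\begin{aligned}
f\in\mathcal M(W)&:\quad|\partial^\alpha f|\lesssim Wh^{-|\alpha|}\quad\text{(all variables)},\\
f(x,P,z)\in\mathcal P(W)&:\quad|\partial_{x,z}^\beta\partial_P^rf|\lesssim W[P]^{-r},\\
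f(q,E,z)\in\mathcal S(W)&:\quad|\partial_y^\alpha\partial_{x,z}^\beta\partial_E^rf|\lesssim W\sigma^{-|\alpha|/2}\langle E\rangle^{-r}.
\end{aligned}$$
A weight is called *constant* if it does not depend on the point; it may depend on $j$. Weights multiply under products, and $\mathcal P(W)\subset\mathcal M(W)$. We use two consequences of the chain rule.

**(R1)** Call a map *tame* if its first derivatives lie in $\mathcal M(1)$. Composition with a tame map preserves $\mathcal M(W)$ for constant $W$. If a tame function has derivative $\gtrsim1$ in one variable, then its inverse in that variable is tame. Both facts follow by rescaling the source and target of the tame map by $h$.

**(R2)** Let $D\in\mathcal S(\kappa\langle E\rangle)$ and $B\in\mathcal S(\kappa)$, and put $f^*=f(q,E+D,z+B)$. Let $W$ be a constant times powers of $\langle E\rangle$ and $\Omega$. Then
$$f\in\mathcal S(W)\ \Longrightarrow\ f^*\in\mathcal S(W),\quad f^*-f\in\mathcal S(\kappa W).$$
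Indeed, $|D|\le\langle E\rangle/2$ for large $j$, so the weights at $E$ and at $E+D$ are comparable. This gives the first assertion. The second follows by integrating $\frac d{dt}f(q,E+tD,z+tB)$ over $t\in[0,1]$.

### Estimates for the model

**Lemma 8.**

*(a) $\Phi\in\mathcal P(\Phi)$.*

*(b) We have $|g|\lesssim\kappa$, $g\in\mathcal S(\langle E\rangle\Omega)$ and $F^{\pm1}\in\mathcal S(\langle E\rangle)$. If $v\in\mathcal P(W)$ with $W$ constant, then $v(x,g,z)\in\mathcal S(W)$.*

*(c) We have $\partial_zg\in\mathcal S(\epsilon h\,\Omega)$, and $g(q,E)$ is independent of $s$ for $|E|\ge6h$.*

*(d) The functions $F^{\pm1}$, $H$, $k_1$ and $k|_{y\notin\Delta}$ are tame. Moreover, $H-H_j\in\mathcal M(\epsilon h)$ on the whole phase space.*

*Proof.* We treat $s$ as an independent variable, on the same footing as $x$. Substituting $s=\chi(z/\rho)$ at the end preserves all the bounds.

(a) Given $x$, let $i\le j$ be the largest index with $b_i(x)\ne0$. If there is none, then $\Phi(x,\cdot)=1$. For $|E|\le E_{i+1}$, the function $L(x,E)$ is independent of $E$ and is at least $\log(1/\epsilon_i)-i$. Hence
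$$G(x,E_{i+1})\ge e^{-2i}h_{i+1}\ge e^{-3j}h.$$
So $\Phi=e^{-L(x,0)}$ for $|P|\le e^{-3j}h$, and the claim holds in that range.

For $|P|\ge e^{-3j}h$ we have $[P]\lesssim|P|$. The function $t=\log|\psi|$ solves
$$t+L(x,e^t)=\log|P|.$$
All derivatives of $L(x,e^t)$ in $(x,s,t)$ are $\lesssim1$. By (2), the $t$-derivative of the left side is at least $1/(4N)$. Thus all derivatives of $\log\Phi$ in $(x,s,\log|P|)$ are $\lesssim1$. This proves (a).

The derivative $\partial_s\Phi$ vanishes unless $b_j(x)\tau_j(\psi)\neq0$. At such points $|\psi|\le E_j$, so $|P|\le h$ by (5), and $\Phi\lesssim\epsilon$ by (3). Therefore
$$\partial_s\Phi\in\mathcal P(\epsilon),\qquad\partial_s\psi\in\mathcal P(\epsilon h),\qquad |K|\le3h\ \text{ on }\operatorname{supp}\partial_s\psi.\tag{11}$$

(b) Let $|E|\le40h$, and let $i$ be the largest index with $E_i\ge40h$. Then $i<j$ and $E_i\le e^{2i}E_{i+1}\lesssim h$. By (5),
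$$|k|\le|G|\le h_i\le\epsilon_i^{1/N}\le E_i^{1/(2N)}\lesssim\kappa.$$
Put $w=u+\Phi(x,k)$, so that $kw=E$. Then $w\gtrsim|E|/\kappa$, and $w\gtrsim\epsilon$ by (4). Hence $w\gtrsim u+\sigma$. The length $\ell=\langle E\rangle/w$ therefore satisfies
$$|k|\le\ell\lesssim[k],\qquad\ell\lesssim\langle E\rangle\Omega.$$

Freeze $w$, $\ell$ and $\langle E\rangle$ at a given point. Measure $y$ in units of $\sqrt w$ and $P$ in units of $\ell$, and consider
$$\frac K{\langle E\rangle}=\frac P\ell\left(\frac uw+\frac\Phi w\right).$$
All rescaled derivatives of this function at the given point are $\lesssim1$. This follows from $|\nabla u|\le C\sqrt u$, part (a), and $\ell\lesssim[k]$. Its rescaled $P$-derivative is $\partial_PK/w\ge\frac12$.

Implicit differentiation, together with $w\gtrsim\sigma$, gives $k\in\mathcal S(\ell)$. Hence $k\in\mathcal S(\langle E\rangle\Omega)$. Since $\ell\lesssim[k]$, the chain rule also gives $v(x,k,z)\in\mathcal S(W)$ for $v\in\mathcal P(W)$.

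By (10), $F\in\mathcal S(\langle E\rangle)$. By (9) and implicit differentiation, the same holds for $F^{-1}$. The substitutions $E\mapsto F^{\pm1}(E)$ thus preserve the classes in question. This transfers the bounds from $k$ to $g$.

(c) By (11) and the proof of (b),
$$\partial_sk=-\partial_s\psi(x,k)\,\partial_Ek\in\mathcal S(\epsilon h\,\Omega).$$
This derivative vanishes for $|E|\ge3h$. Hence $\partial_sF\in\mathcal S(\epsilon h)$, and $\partial_sF$ also vanishes for $|E|\ge3h$. The claim follows from (9) and the identity
$$\partial_sg=(\partial_sk-\partial_Ek\,\partial_sF/F')\circ F^{-1}.$$

(d) By (a), $K$ is tame. By (R1), so are $k_1$ and $k|_{y\notin\Delta}$, and by (11) their $s$-derivatives lie in $\mathcal M(\epsilon h)$.

It follows that $\Phi(x,k_1)$ and $\partial_P\psi(x,k)|_{y\notin\Delta}$ lie in $\mathcal M(1)$, with $s$-derivatives in $\mathcal M(\epsilon)$. By (8), $F'\in\mathcal M(1)$ and $\partial_sF'\in\mathcal M(\epsilon)$. Since $F(0)=0$, we get $\partial_sF\in\mathcal M(\epsilon h)$.

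So $F$, $F^{-1}$ and $H$ are tame, and
$$\partial_sH_{j,s}=(\partial_sF)(K)+F'(K)\,\partial_s\psi\in\mathcal M(\epsilon h).$$
This bound is global, because the left side vanishes where $|K|\ge3h$. Integrating in $s$ completes the proof. ∎

### Two linear lemmas

**Lemma 9.** *Let $W$ be constant, and let $f\in\mathcal S(W\langle E\rangle\Omega)$ satisfy $\int f\,dq=0$. Then the zero-mean solution of $\partial_\theta S=f$ satisfies $\nabla'S\in\mathcal S(W\kappa)$.*

*Proof.* Put $\Lambda_\nu=1+\sqrt\sigma|\nu_y|+|\nu_x|$. Integration by parts and (10) give $|\hat f(\nu)|\lesssim W\langle E\rangle\Lambda_\nu^{-r}$ for every $r$. For $0<\eta\le1$,
$$|\nu|(1+|\nu_y|)^{1+\eta}(1+|\nu_x|)^d\le\sigma^{-1-\eta/2}\Lambda_\nu^{d+3}.$$
Since $\sigma\ge\epsilon^2$ and $\eta$ is arbitrary, (1) gives, for every $r$,
$$\sum_{\nu\ne0}\Lambda_\nu^r\,\frac{|\nu|\,|\hat f(\nu)|}{|\nu\cdot\theta|}\lesssim\frac{W\langle E\rangle}\sigma=W\kappa.$$
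This bounds $\nabla'S$ and its $q$-derivatives as required. The same argument applies to the $(E,z)$-derivatives of $f$. ∎

The next lemma is the key point. It realizes a prescribed average, which may vary on the energy scale $\epsilon h$, by a function that varies only on the much larger scale $h$.

**Lemma 10 (smooth counterterms).** *To every smooth $\gamma(E,z)$ supported in $\{|E|\le6h\}$ one can assign, linearly, a smooth function $V(q,P,z)$ supported in $\{|H|\le6h\}$, with the following properties.*

- *The function $\mathcal R\gamma:=V(q,g,z)$ satisfies $\int(\mathcal R\gamma)\,\partial_Eg\,dq=\gamma$.*
- *If $\gamma(\cdot,z)=0$, then $V(\cdot,\cdot,z)=0$.*
- *If $\gamma\in\mathcal S(W)$ with $W$ constant, then $\mathcal R\gamma\in\mathcal S(W)$ and $V\in\mathcal M(W)$.*

*Proof.* Choose a rescaled bump function $\beta(x)$, supported in $\{|x|<4^{-j-2}\}$, with $\int\beta=1$. Its derivatives are $\lesssim1$. On its support, $\psi$ equals $\psi_0(P,z):=\psi(0,P,z)$.

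At $x=0$ we have $[P]\Phi\le2\langle\psi_0\rangle$. This is clear for $|P|\ge h$. For $|P|\le h$, we have $|\psi_0|\le E_j$ and hence $\Phi\le\epsilon$, which gives the inequality. By Lemma 8(a), it follows that $\psi_0\in\mathcal P(\langle\psi_0\rangle)$.

Put
$$\hat\gamma=(\gamma\circ F)F',\qquad v=2\beta(x)\,\hat\gamma(\psi_0(P,z),z),\qquad V_0=P\,\partial_Pv.$$
Then $\hat\gamma\in\mathcal S(W)$, so the chain rule gives $v,V_0\in\mathcal P(W)\subset\mathcal M(W)$. By Lemma 8(b) and (10), the functions
$$U_0=V_0(x,g,z),\qquad\gamma_0=\int U_0\,\partial_Eg\,dq$$
both lie in $\mathcal S(W)$.

Since $\frac12\int v(x,G)\,dx=\hat\gamma$, identity (7) gives
$$\big((\gamma_0-\gamma)\circ F\big)F'=-\frac12\int v(x,k_1)\,dx+\int_{y\notin\Delta}V_0(x,k)\,\partial_Ek\,dq.$$
By Lemma 8(d), the right side lies in $\mathcal M(W)$. Therefore $\gamma_0-\gamma\in\mathcal M(W)$.

Let $\zeta(E)$ be a fixed cutoff function of $E/h$, equal to $1$ for $|E|\le h$ and to $0$ for $|E|\ge2h$. Set
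$$c=\gamma-\zeta\gamma_0=(1-\zeta)\gamma+\zeta(\gamma-\gamma_0).$$
The first expression shows that $c\in\mathcal S(W)$. The second shows that $c\in\mathcal M(W)$, because $\langle E\rangle\ge h$ on the support of $1-\zeta$.

Define
$$V=\zeta(H)V_0+c(H,z).$$
Since $H$ is tame, $V\in\mathcal M(W)$. Also $\mathcal R\gamma=\zeta U_0+c\in\mathcal S(W)$. By (6), its average against $\partial_Eg\,dq$ is $\zeta\gamma_0+c=\gamma$. The support properties are immediate from the formulas. ∎

## 6. Proof of Proposition 7

We first solve $(H+V)\circ\Psi_S=E$ to high order. Put $B=\nabla'S$ and $U=V(q,g,z)$, and let $E+D$ stand for the value of $H$ on the torus. The equation becomes the system
$$E+\partial_\theta S=g^*,\qquad D+U^*=0.$$
Here $f^*=f(q,E+D,a+B)$, and unstarred functions are evaluated at $(q,E,a)$.

### Step 1: iteration

For a triple $X=(B,D,U)$, put
$$Q_1(X)=g^*-g-D\,\partial_Eg,\qquad Q_2(X)=U^*-U.$$
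Start with $X_0=0$, and define
$$\begin{aligned}
\gamma_{n+1}&=\int\big(Q_1(X_n)-Q_2(X_n)\,\partial_Eg\big)\,dq,\\
U_{n+1}&=\mathcal R\gamma_{n+1},\\
D_{n+1}&=-U_{n+1}-Q_2(X_n),\\
\partial_\theta S_{n+1}&=g-E+D_{n+1}\,\partial_Eg+Q_1(X_n),\qquad B_{n+1}=\nabla'S_{n+1}.
\end{aligned}\tag{12}$$
By (6) and Lemma 10, the right side of the equation for $S_{n+1}$ has zero mean. We take the zero-mean solution.

Call a function *localized* if it vanishes for $|E|\ge6h$, and also whenever the distance from $|a|$ to $[3\rho,4\rho]$ exceeds some number that is $\lesssim\kappa$.

We claim that for every $n\ge1$, the functions $D_n$ and $U_n$ are localized, and
$$B_n-B_{n-1}\in\mathcal S(\kappa^n),\qquad D_n-D_{n-1},\ U_n-U_{n-1}\in\mathcal S(\epsilon h\kappa^{n-1}).\tag{13}$$

For $n=1$ we have $D_1=U_1=0$, and $B_1\in\mathcal S(\kappa)$ by Lemmas 8(b) and 9.

Assume the claim up to $n$. Since $D_1=U_1=0$, every triple on the segment from $X_{n-1}$ to $X_n$ has $B\in\mathcal S(\kappa)$ and $D,U\in\mathcal S(\epsilon h\kappa)$. So (R2) applies. Also, $E+D$ stays in $[-8h,8h]$ because $D$ is localized.

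Let a dot denote the derivative along this segment. Then
$$\begin{aligned}
\dot Q_1&=(\partial_zg)^*\dot B+\big((\partial_Eg)^*-\partial_Eg\big)\dot D,\\
\dot Q_2&=\big((\dot U)^*-\dot U\big)+(\partial_zU)^*\dot B+(\partial_EU)^*\dot D.
\end{aligned}$$
We know that
$$\partial_zg\in\mathcal S(\epsilon h\,\Omega),\quad\partial_Eg\in\mathcal S(\Omega),\quad\partial_zU\in\mathcal S(\epsilon h\kappa),\quad\partial_EU\in\mathcal S(\kappa).$$
With (13) and (R2), these give
$$Q_1(X_n)-Q_1(X_{n-1})\in\mathcal S(\epsilon h\kappa^n\Omega),\qquad Q_2(X_n)-Q_2(X_{n-1})\in\mathcal S(\epsilon h\kappa^n).\tag{14}$$

By (10), $\gamma_{n+1}-\gamma_n\in\mathcal S(\epsilon h\kappa^n)$. Lemma 10 and (14) then give the bounds in (13) for $U_{n+1}-U_n$ and $D_{n+1}-D_n$. Hence
$$\partial_\theta(S_{n+1}-S_n)\in\mathcal S(\kappa^n\langle E\rangle\Omega),$$
and Lemma 9 gives $B_{n+1}-B_n\in\mathcal S(\kappa^{n+1})$.

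Finally, $\partial_zg$ is supported in $\{|E|\le6h,\ 3\rho\le|z|\le4\rho\}$, and $|B_n|\lesssim\kappa$. So $Q_1(X_n)$ and $Q_2(X_n)$ are localized, and hence so are $U_{n+1}$ and $D_{n+1}$. This proves the claim.

### Step 2: removing the error

We stop at a step $n$ that depends only on $N$, and drop the index. Let $V\in\mathcal M(\epsilon h)$ be the function assigned to $\gamma_n$ by Lemma 10. Let $R_1$ and $R_2$ be the two differences in (14); both are localized. By (12),
$$E+\partial_\theta S=g^*-R_1,\qquad D+U^*=R_2.\tag{15}$$

Define $\widehat D$ and $R$ by
$$H\circ\Psi_S=E+\widehat D,\qquad(H+V)\circ\Psi_S=E+R.$$
At the point $(q,g^*,a+B)$, the function $H$ equals $E+D$ and $H+V$ equals $E+R_2$. Thus
$$\begin{aligned}
\widehat D-D&=-R_1\int_0^1\partial_PH(q,g^*-tR_1,a+B)\,dt,\\
R&=R_2-R_1\int_0^1\partial_P(H+V)(q,g^*-tR_1,a+B)\,dt.
\end{aligned}$$
In particular, $\widehat D$ and $R$ are localized.

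All the scales $h$, $\sqrt\sigma$ and $\langle E\rangle$ are at least $\epsilon^2$. So the derivatives of order $r$ of $H$, $V$, $g^*$, $B$ and $D$ are $\lesssim\epsilon^{-2r}$, and those of $R_1$ and $R_2$ are $\lesssim\epsilon^{-2r}\kappa^n$. For large $n$, the segments in the integrals lie in $\{|H|\le8h\}$, since $\partial_PH$ is bounded by (4) and (9). Consequently
$$\|\widehat D-D\|_{C^N}+\|R\|_{C^N}\lesssim\epsilon^{-C}\kappa^n,\tag{16}$$
where the exponent $C$ depends on $N$ but not on $n$. Since $\kappa\le\epsilon^{1/(2N^2)}$, we can make the right side smaller than any prescribed power of $\epsilon$ by choosing $n$.

In the coordinates $(q,H,z)$ on its target, $\Psi_S$ is the map
$$\Theta(q,E,a)=(q,\;E+\widehat D,\;a+B).$$
Give $(E,a)$-space the norm $|E|/(\epsilon h)+|a|$. By (13) and (16), for large $n$ and $j$, the map $(E,a)\mapsto(\widehat D,B)$ is $\frac12$-Lipschitz for each fixed $q$. Moreover $|\widehat D|\le h$, and $\widehat D=0$ for $|E|\ge6h$. By the contraction principle, $\Theta$ is a diffeomorphism of the slab $\{|E|<8h\}$ that maps $\{|E|\le6h\}$ onto itself.

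The derivatives of $\Theta$ up to order $N$, and the inverse of its Jacobian matrix, are bounded by powers of $1/\epsilon$ whose exponents do not depend on $n$. The same is therefore true of the derivatives of $\Psi_S^{-1}$ up to order $N$. By (16), we can now fix $n$ so that, for large $j$,
$$\|R\circ\Psi_S^{-1}\|_{C^N}\le\epsilon.$$

Extend $R\circ\Psi_S^{-1}$ by zero, and define
$$\widetilde H_j=H+V-R\circ\Psi_S^{-1},\qquad Z_j=\{|H|\le6h,\ 2\rho\le|z|\le5\rho\}.$$
Then $\widetilde H_j\circ\Psi_S=E$ holds exactly.

### Step 3: the four properties

For large $j$, Lemma 8(b) gives $\{|H|\le8h\}\subset\{|P|<1\}$. Localization shows that $V$ and $R\circ\Psi_S^{-1}$ are supported in $Z_j$. Together with Lemma 8(c), this proves (i) and (ii).

Each point of $Z_j$ lies on a torus $\Psi_S(\mathbb T^d\times\{(E,a)\})$ with $|E|\le6h$. This torus lies in $\{|H|\le6h\}$, and on it $z$ varies by at most $2\sup|B|<\rho$. Lemma 6 now gives (iii).

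Finally, $H-H_j$ and $V$ lie in $\mathcal M(\epsilon h)$, and the last term of $\widetilde H_j$ has $C^N$-norm at most $\epsilon$. This gives (iv).

For a given $N$, only finitely many estimates were used. They all hold beyond a single threshold $J(N)$. ∎

## 7. Proof of Theorem 4

Let $j_0=J(1)$. Take $N_j=1$ for $j\le j_0$. Then let $N_j$ increase to infinity so slowly that $j\ge J(N_j)$ for all $j\ge j_0$. This is possible because $J(N)$ does not depend on the earlier terms of the sequence. We have
$$\frac{\log h_j}{\log\epsilon_j}=\frac{\sum_{i<j}i/N_i}{\sum_{i<j}i}\longrightarrow0.$$
By Proposition 7(iv), the series $\sum_{j\ge j_0}(\widetilde H_j-H_j)$ therefore converges in every $C^r$. Its sum is supported in $\{|P|\le1,\ |z|\le1\}$.

### The outer cutoff

Let $g_0(q,E)$ be the inverse of $H_{j_0}$ in $P$. We have $g_0(q,0)=0$ and $c_0\le\partial_Eg_0\le1/c_0$ for some $c_0\in(0,1)$.

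Choose a compactly supported cutoff $\zeta_1(E)$, equal to $1$ on $[-20,20]$, with $\sup|E\zeta_1'|$ so small that
$$g^\flat=E+\zeta_1(E)(g_0-E)$$
satisfies $\partial_Eg^\flat\ge c_0/2$. By (6), the equation $\partial_\theta S^\flat=g^\flat-E$ has a smooth solution with compact support in $E$.

Put $S=\chi(a/\Lambda)S^\flat$, where $\Lambda$ is a large constant. The map $\Psi_S$ is the identity outside a compact set. Its Jacobian determinant is
$$1-\chi+\chi\,\partial_Eg^\flat+O(1/\Lambda)>0.$$
For each $q$, it is a proper local diffeomorphism of Euclidean space, and hence a diffeomorphism.

Define $H^\flat$ by $H^\flat\circ\Psi_S=E$. If $\Lambda\ge2+2\sup|\nabla'S^\flat|$, it has the following properties.

- $H^\flat=P$ outside a compact set.
- $H^\flat$ has no periodic orbits, by Lemma 6.
- An orbit of $H^\flat$ that meets $\{|z|\ge2\Lambda\}$ stays in $\{|z|>1\}$.
- On $\{|z|\le2\Lambda\}$, the function $H^\flat$ is the inverse of $g^\flat$. So there $\partial_zH^\flat=0$ and $\partial_PH^\flat>0$.
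- $H^\flat=H_{j_0}$ on $\{|P|\le2,\ |z|\le2\}$, because $|H_{j_0}|\le10|P|$.

Now set
$$\mathcal H=H^\flat+\sum_{j\ge j_0}(\widetilde H_j-H_j).$$
This function is smooth and equals $P$ outside a compact set. By Proposition 7(i), the sum telescopes, and for $j\ge j_0$,
$$\mathcal H=\widetilde H_j\quad\text{on }\{|P|<2,\ \rho_j/2<|z|<20\rho_j\}.\tag{17}$$

### The set $z=0$

On $\{z=0\}$ all $z$-derivatives of $\mathcal H$ vanish, because this holds term by term. For $|P|<2$, we have $\mathcal H(q,P,0)=\lim_jH_j(q,P)$.

Near a point with $P\ne0$, the sequence $K_j$ is eventually constant, since $K_{j+1}=K_j$ for $|P|\ge h_j$. So is the sequence $H_j$, since $F_{j+1}=F_j$ for $|E|\ge3h_j$. Hence $\partial_P\mathcal H>0$ at such points.

At $P=0$ we have $\mathcal H=0$, and
$$\phi(q):=\partial_P\mathcal H(q,0,0)=\lim_jF_j'(0)\Big(u(y)+\exp\Big(-\sum_{i<j}i\,b_i(x)\Big)\Big).$$
By (9), $F_j'(0)\in[\frac15,2]$. The exponential is eventually a positive constant if $x\ne0$, and it tends to $0$ if $x=0$. Thus $\phi\ge0$, and $\phi$ vanishes exactly at $q=0$. This proves item 4.

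On $\{z=0\}$, the non-negative function $\partial_P\mathcal H$ vanishes at $o$, so its differential vanishes at $o$ too. All pure $q$-derivatives of $\mathcal H$, and all derivatives involving $z$, also vanish at $o$. This proves item 2.

### Periodic orbits

Let $\Gamma$ be a periodic orbit of $\mathcal H$.

Suppose $\Gamma$ meets $\{|z|\ge2\Lambda\}$. The $H^\flat$-orbit through a point of intersection stays in the region where $\mathcal H=H^\flat$, so it equals $\Gamma$. This is impossible, since $H^\flat$ has no periodic orbits.

In the same way, Proposition 7(iii) and (17) show that $\Gamma$ meets no $Z_j$.

At every remaining point we have $\partial_z\mathcal H=0$ and $\partial_P\mathcal H\ge0$, with $\partial_P\mathcal H=0$ only at $o$. This follows from the properties of $H^\flat$, from (17) and Proposition 7(ii), and from the discussion of $\{z=0\}$.

So $\dot q=(\partial_P\mathcal H)\,\theta$ along $\Gamma$, and
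$$\Big(\int_\Gamma\partial_P\mathcal H\,dt\Big)\theta\in\mathbb Z^d.$$
No non-zero multiple of $\theta$ lies in $\mathbb Z^d$. Hence the integral vanishes, and $\Gamma=\{o\}$. This proves item 3.

Finally, replace $\mathcal H$ by $t\,\mathcal H(q,p/t,\lambda/t)$ for small $t>0$. This conjugates the flow by a dilation in $(p,\lambda)$, so it preserves items 2–4, and it gives item 1. ∎

## References

[ABF] M. Atallah, M. Batoréo, B. Ferreira, *The number of periodic points of surface symplectic diffeomorphisms*, arXiv:2409.14962.

[AGZ] P. Albers, H. Geiges, K. Zehmisch, *Reeb dynamics inspired by Katok's example in Finsler geometry*, arXiv:1705.08126.

[Br] B. Bramham, *Pseudo-rotations with sufficiently Liouvillean rotation number are $C^0$-rigid*, arXiv:1205.6243.

[CGG1] E. Çineli, V. Ginzburg, B. Gürel, *Closed orbits of dynamically convex Reeb flows: towards the HZ- and multiplicity conjectures*, arXiv:2410.13093.

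[CGG2] E. Çineli, V. Ginzburg, B. Gürel, *On the Hofer–Zehnder conjecture for Reeb flows without symmetry*, arXiv:2611.17542.

[CHHL] D. Cristofaro-Gardiner, U. Hryniewicz, M. Hutchings, H. Liu, *Proof of Hofer–Wysocki–Zehnder's two or infinity conjecture*, arXiv:2310.07636.

[Fr] J. Franks, *Geodesics on $S^2$ and periodic points of annulus homeomorphisms*, Invent. Math. 108 (1992).

[GG] V. Ginzburg, B. Gürel, *Hamiltonian pseudo-rotations of projective spaces*, arXiv:1712.09766.

[GS] V. Guillemin, S. Sternberg, *Symplectic Techniques in Physics*, Cambridge University Press, 1984.

[HWZ] H. Hofer, K. Wysocki, E. Zehnder, *The dynamics on three-dimensional strictly convex energy surfaces*, Ann. of Math. 148 (1998).

[HZ] H. Hofer, E. Zehnder, *Symplectic Invariants and Hamiltonian Dynamics*, Birkhäuser, 1994.

[Ka] A. Katok, *Ergodic perturbations of degenerate integrable Hamiltonian systems*, Izv. Akad. Nauk SSSR Ser. Mat. 37 (1973).

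[LO] L. Liu, Y. Ou, *Three elliptic closed characteristics on the non-degenerate compact convex hypersurfaces in $\mathbb R^6$*, arXiv:2603.12656.

[Mo] J. Moser, *Convergent series expansions for quasi-periodic motions*, Math. Ann. 169 (1967).

[Ox] J. Oxtoby, *Stepanoff flows on the torus*, Proc. Amer. Math. Soc. 4 (1953).

[Sh] E. Shelukhin, *On the Hofer–Zehnder conjecture*, Ann. of Math. 195 (2022).

[St] T. Stalljohann, *Periodic orbits for perturbations of Zoll contact forms*, arXiv:2608.17578.

[WHL] W. Wang, X. Hu, Y. Long, *Resonance identity, stability, and multiplicity of closed characteristics on compact convex hypersurfaces*, Duke Math. J. 139 (2007).
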